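# ELEMENTARY DIVISORS OF SHAFAREVICH–TATE GROUPS IN $\mathbb Z_p$-EXTENSIONS

Claude

*Autonomous unpublished manuscript*

Abstract: *We study the $p$-primary Shafarevich–Tate group of an abelian variety, modulo its divisible part, along an arbitrary $\mathbb Z_p$-extension of a number field, with no condition on $p$ or on the reduction. For each $k$, the number of its cyclic factors of order $p^k$ obeys a formula of Iwasawa type with periodic coefficients. When the Selmer coranks are bounded, we obtain its complete structure as an abelian group in terms of finitely many invariants. This applies to every elliptic curve over $\mathbb Q$ in the cyclotomic tower.*

In his 1972 memoir on towers of number fields ([18]), Mazur carries Iwasawa's class number formula over to the Shafarevich–Tate group of an abelian variety with ordinary reduction (see also [16]). For an elliptic curve $E/\mathbb Q$ with supersingular reduction, Kurihara [15] computes the groups along the cyclotomic tower when $L(E,1)/\Omega_E$ is a unit. Perrin-Riou [20, théorème 5.1.1] gives their order without that condition, by a formula whose coefficients depend on the parity of the layer. Kobayashi [14] and Sprung [24] interpret these coefficients through signed Selmer groups, the algebraic counterparts of Pollack's functions [21].

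Such formulas have since been proved over certain number fields unramified at $p$ ([10], [17]), for abelian varieties of $\mathrm{GL}_2$-type ([11]), and for some CM curves with additive reduction ([7]). They give the order of the group. For class groups, Grandet and Jaulent [9] also give the elementary divisors when $\mu=0$. At supersingular primes, the only results of that kind known to us concern minimal cases such as Kurihara's.

In this article, $A$ is any abelian variety over a number field $F$, $p$ is any prime, and $F_\infty=\bigcup F_n$ is any $\mathbb Z_p$-extension. Let $Ш_n$ be the quotient of $Ш(A/F_n)(p)$ by its divisible part, and let $m_k(n)$ be the number of its cyclic factors of order $p^k$. We prove in Theorem 5.1.1, **with no further hypothesis**, that for each $k$ and large $n$
$$m_k(n)=\mu_{k,n}\,p^n+\lambda_{k,n},$$
with rational coefficients periodic in $n$. We also obtain the asymptotic size of $Ш_n$. If the coranks of the Selmer groups are bounded, we determine **the whole group**: there are integers $k_0,n_0,c_1,\dots,c_r$ such that for $n\ge n_0$
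$$Ш_n\simeq\bigoplus_{k=1}^{k_0}(\mathbb Z/p^k)^{m_k(n)}\ \oplus\bigoplus_{j=n_0+1}^{n}(\mathbb Z/p^{\,n-j+k_0+1})^{m_{k_0+1}(j)}\ \oplus\ \bigoplus_{i=1}^r\mathbb Z/p^{\,n+c_i}.\tag{$*$}$$
A formula of Perrin-Riou's shape for the order follows, in the same generality. When the coranks are unbounded, we do not obtain an exact formula for the order.

The main step is local. We identify the Iwasawa cohomology of any ramified $\mathbb Z_p$-extension with an overconvergent $(\varphi,\Gamma)$-module, in such a way that local points correspond to the Hodge–Tate filtration. The model is the cyclotomic description by $D^{\psi=0}$, due to Colmez [5] and used for de Rham representations by Rodrigues Jacinto [22]. The basic tool is Tate's normalised trace [25].

## 1. Period rings and cohomology near the boundary of the weight space

**1.1.** Let $C=\mathbb C_p$, with tilt $C^\flat$. Let $\varepsilon=(\zeta_n)_n\in C^\flat$, with $\zeta_n$ of order $p^n$. Put $\varpi=\varepsilon-1$, and normalise the valuation of $C^\flat$ by $v(\varpi)=1$. Put $\mathbf A=W(\mathcal O_{C^\flat})$, $\pi=[\varepsilon]-1$ and $\rho_n=|\zeta_n-1|$.

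Let $\Lambda=\mathbb Z_p[[X]]$, $\omega_n=(1+X)^{p^n}-1$, $\xi_n=\omega_n/\omega_{n-1}$ and $t=\log(1+X)$. Write $\mathcal R^+$ for the ring of functions on the open unit disc over $\mathbb Q_p$, $\mathcal R$ for the Robba ring, and $\mathcal E^\dagger$ for its field of bounded elements.

For $x=\sum p^k[x_k]$ put $|x|_n=\sup_k p^{-k}\rho_n^{v(x_k)}$. Let $\mathbf B^+$ be the completion of $\mathbf A[1/p]$ for these norms, and let $\widetilde{\mathbf B}^\dagger\subset W(C^\flat)[1/p]$ be the field of overconvergent elements. Both lie in the extended Robba ring $\widetilde{\mathcal R}$, in which $\mathcal R$ embeds by $X\mapsto\pi$. Put $\theta_n=\theta\circ\varphi^{-n}$. We use the following standard facts, valid for large $n$ ([1], [4], [13]).

- The norm $|\cdot|_n$ is multiplicative and induces on $\mathcal R$ the norm of the circle $|X|=\rho_n$. Moreover $|\varphi x|_{n+1}=|x|_n$.
- An element $x\in\widetilde{\mathcal R}$ lies in $\widetilde{\mathbf B}^\dagger$ if and only if $|x|_n$ is bounded. Then $|x|_n$ and $|\theta_n(x)|$ tend to the $p$-adic absolute value of $x$.
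- A finite Galois extension $L/\mathbb Q_p$ defines a Galois extension $\mathcal E_L^\dagger\subset\widetilde{\mathbf B}^\dagger$ of $\mathcal E^\dagger$, with group $\mathrm{Gal}(L(\mu_{p^\infty})/\mathbb Q_p(\mu_{p^\infty}))$. The ring $\mathcal R_L=\mathcal R\otimes\mathcal E^\dagger_L$ is again a Robba ring, and $\theta_n$ identifies its fibre at $\xi_n$ with $L(\zeta_n)$.

In §§1–3, $K$ is a finite extension of $\mathbb Q_p$ and $\kappa:G_K\to\mathbb Z_p$ is a continuous homomorphism that is nontrivial on inertia. We write $M(\kappa)$ for the twist of $M$ by $(1+X)^\kappa$, and $\chi_n=\zeta_n^\kappa$. As coefficients for cohomology, the rings in the variable $X$ and their residue fields always carry the *trivial* Galois action.

The group $G_K$ has $p$-cohomological dimension $2$, and $\dim H^i(G_K,M)=O(\dim M)$ for simple $\mathbb F_p$-modules $M$. So $\mathbb Z_p$ has a resolution of length $2$ by finitely generated projective $\mathbb Z_p[[G_K]]$-modules. We use it to define the cochain complexes $C^\bullet(G_K,M)$, which then commute with base change.

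**1.2. Localisation modulo $p$.** Fix $J\ge2$ and put $\nu=p^J$. Consider the disc over $C^\flat$ with coordinate $X$, on which $G_K$ acts through the coefficients. Let $Z_0$ be the annulus $2/3\le v(X)\le 2p/3$, and let $Z_1$ be the circle $v(X)=2p/3$. Cover $Z_0$ by the two stable affinoids
$$\Omega=\{v(1+X-\varepsilon^c)\ge\nu\text{ for some }c\in\mathbb Z_p^\times\},\qquad \Omega'=\{v(1+X-\varepsilon^c)\le\nu\text{ for all }c\in\mathbb Z_p^\times\}.$$
Thus $\Omega$ is a disjoint union of discs indexed by $(\mathbb Z/p^J)^\times$.

**1.2.1. Lemma.** *If $Z$ is $Z_1$, $\Omega'$ or $\Omega\cap\Omega'$, then $H^i(G_K,\mathcal O(Z)(\kappa))=0$ for all $i$.*

*Proof.* The only power of $p$ in $[2/3,2p/3]$ is $1$. Hence $v(1+X-\varepsilon^c)\le\nu$ on $Z$ for every $c\in\mathbb Q_p$. Choose $j$ with $q=p^{j-1}(p-1)>p\nu+1$. By Hochschild–Serre we may assume $\zeta_j\in K$.

Let $K_\infty=\bigcup K_m$ be the $\mathbb Z_p$-extension cut out by $\kappa$. Choose a generator $\gamma$ of its group with $\kappa(\gamma)=p^a$, and put $\gamma_m=\gamma^{p^m}$. The completion of $K_\infty$ is perfectoid; let $K^\flat$ be its tilt. There is $\eta=1+u\in K^\flat$, with $\eta\equiv\varepsilon^{1/p}\bmod u^q$, and an equivariant isomorphism
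$$\mathcal O_{K^\flat}/u^q\simeq\mathcal O_{K_\infty}/p,\qquad \eta\mapsto\zeta_j .$$

Replacing $\varepsilon$ by $\eta^p$ in the inequalities shows that $Z$ is defined over $\mathbb F_p((u))$. Let $\mathcal C_0$ be its ring of power-bounded functions over this field, and put $\mathcal C=\mathcal C_0\widehat\otimes\mathcal O_{K^\flat}$. By almost étale descent from $C^\flat$ to $K^\flat$, we must show that $(1+X)^{p^a}\gamma-1$ is bijective on $\mathcal C[1/u]$.

This ring is free over its subring of $p^{a+m}$-th powers, on the basis $X^i$, $i<p^{a+m}$. The $p^m$-th power of our operator sends $X^if^{p^{a+m}}$ to $X^i(\Delta f)^{p^{a+m}}$, where $\Delta=(1+X)\gamma_m-1$. It therefore suffices to invert $\Delta$ for one large $m$.

The ring $\mathcal C_0$ is topologically finitely generated. So for large $m$, $\gamma_m$ preserves $\mathcal C$ and acts through the second factor on
$$\mathcal C/u^q=(\mathcal C_0/u^q)\otimes_{\mathbb Z_p[\zeta_j]}\mathcal O_{K_\infty}.$$
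The field $K_\infty$ is the direct sum of the eigenspaces $\{\gamma_{m+i}=\zeta_j^c\}$, with $c$ modulo $p^j$, where either $i=0$, or $i\ge1$ and $p\nmid c$. If $y\neq0$ lies in such an eigenspace, the projector onto it is $x\mapsto y\,\mathrm{tr}_{m+i}(x/y)$. Here $\mathrm{tr}_{m+i}$ is the normalised trace to $K_{m+i}$, whose norm tends to $1$ as $m\to\infty$ ([25, §3.1]). So for large $m$, the sum of the integral eigenspaces contains $(\zeta_j-1)\mathcal O_{K_\infty}$.

On the component $(i,c)$, the operator $\Delta^{p^i}$ is multiplication by $(1+X)^{p^i}\eta^c-1$. On $Z$, this function has valuation at most $\nu$ if $i=0$, and valuation $1/p$ if $i\ge1$. It therefore divides $u^{p\nu}$ in $\mathcal C_0$. We obtain an operator $\Delta'$ on $\mathcal C/u^q$ with $\Delta\Delta'=\Delta'\Delta=u^{p\nu+1}$. Since $q>p\nu+1$, the operator $\Delta$ is injective on $\mathcal C[1/u]$, and it is surjective by successive approximation. $\square$

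**1.2.2. Proposition.** *The inclusion $\mathbb F_p((X))\subset\mathcal O(\Omega)$ induces isomorphisms on $H^i(G_K,-(\kappa))$.*

*Proof.* Let $\varphi$ raise the coefficients to the $p$-th power. The sequence
$$0\to\mathbb F_p((X))\to\mathcal O(Z_0)\xrightarrow{\varphi-1}\mathcal O(Z_1)\to0$$
is exact. Indeed, given $\sum f_iX^i\in\mathcal O(Z_1)$, we can solve $g_i^p-g_i=f_i$ with $v(g_i)\ge\max(v(f_i),v(f_i)/p)$, and then $\sum g_iX^i$ converges on $Z_0$. Now apply Lemma 1.2.1 to this sequence and to the Mayer–Vietoris sequence of $Z_0=\Omega\cup\Omega'$. $\square$

**1.3. Overconvergence.** For $N\ge\nu$ put
$$\mathcal E_N=\Lambda\langle p/X^N\rangle[1/X],\qquad \widetilde{\mathbf A}_N=\mathbf A\langle p/\pi^N\rangle[1/\pi],\qquad \mathcal O=\widetilde{\mathbf A}_N\langle Y\rangle,$$
the completions being $X$-adic and $\pi$-adic. Then $\bigcup_N\mathcal E_N[1/p]=\mathcal E^\dagger$. Make $\mathcal O$ an $\mathcal E_N$-algebra by $X=\pi+\pi^\nu Y$.

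The group $G_J=G_{\mathbb Q_p(\zeta_J)}$ fixes $\pi$ modulo $\pi^\nu$. Its action on $\widetilde{\mathbf A}_N$ therefore extends to an action on $\mathcal O$ fixing $X$. Put $\mathcal O'=\mathrm{Ind}_{G_J}^{G_{\mathbb Q_p}}\mathcal O$, so that $\mathcal O'/p=\mathcal O(\Omega)$.

**1.3.1. Proposition.** *For large $N$, the map $C^\bullet(G_K,\mathcal E_N(\kappa))\to C^\bullet(G_K,\mathcal O'(\kappa))$ is a homotopy equivalence of complexes of Banach $\mathcal E_N$-modules.*

*Proof.* The ring $\mathbf A$ is the completion of a free $\mathbb Z_p[[\pi]]$-module. Using $(\pi-X)/X^\nu$ in place of $Y$, we see that $\mathcal O$ has an orthonormal basis over $\mathcal E_N$ that is independent of $N$. So the terms of the cone are direct summands of modules with such bases.

Modulo $p$, the cone is an exact complex of Banach spaces over the discretely valued field $\mathbb F_p((X))$. It therefore has a continuous contracting homotopy. Lift its matrices to obtain $h$, over some $\mathcal E_{N_0}$. Then $dh+hd-1$ is $p$ times a bounded matrix, so it has norm $<1$ over $\mathcal E_N$ for large $N$. Thus $dh+hd$ is invertible and the cone is contractible. $\square$

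Let $L\supset K$ be finite Galois over $\mathbb Q_p$. Choose an integral primitive element of the residue field of $\mathcal E^\dagger_L$ over $\mathbb F_p((X))$, and lift its minimal polynomial to a monic $f(X,\cdot)$ over $\Lambda$. For large $N$, the discriminant of $f$ is $X^b$ times a unit of $\Lambda\langle p/X^N\rangle$, and $f(\pi,\cdot)$ has a root $y_0\in\mathbf A\langle p/\pi^N\rangle$ that generates $\mathcal E_L^\dagger$.

Choose $J$ so large that $\nu>2b$, that $G_{L(\zeta_J)}$ fixes $y_0$ modulo $\pi^{b+1}$, and that its cyclotomic image is $1+p^J\mathbb Z_p$. Replace $L$ by $L(\zeta_J)$, which does not change $\mathcal E_L^\dagger$, and then increase $N$.

By Hensel's lemma, $f(X,\cdot)$ has a unique root $y\in\mathcal O$ congruent to $y_0$ modulo $\pi^{b+1}$. By uniqueness, $y$ is fixed by $G_L$. Its conjugates under $G_J/G_L$ are all the roots of $f(X,\cdot)$. So the étale algebra $\mathcal E_{L,N}=\mathcal E_N[y]$ satisfies
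$$\mathcal O'\otimes_{\mathcal E_N}\mathcal E_{L,N}=\mathrm{Ind}_{G_L}^{G_{\mathbb Q_p}}\mathcal O.$$
Let $\tau$ run over representatives of $G_{\mathbb Q_p}/G_K$, and put $\kappa^\tau(g)=\kappa(\tau^{-1}g\tau)$. Proposition 1.3.1 and Shapiro's lemma give a homotopy equivalence
$$C^\bullet(G_K,\mathcal E_{L,N}(\kappa))\simeq\bigoplus_\tau C^\bullet(G_L,\mathcal O(\kappa^\tau)).$$
Over the field $\mathcal E_L^\dagger$, the left side has cohomology only in degree $1$. So after increasing $N$ and inverting $p$, *each summand is homotopy equivalent to a finite free module $\mathcal L_\tau$ placed in degree $1$.* This remains true after any completed base change.

For large $n$, view $L(\zeta_n)$ as an $\mathcal E_{L,N}$-algebra through $\theta_n$. There is a $G_L$-equivariant homomorphism
$$\mathrm{ev}_n:\mathcal O\to C\otimes_LL(\zeta_n),$$
equal to $\theta_n\otimes1$ on $\widetilde{\mathbf A}_N$ and sending $X$ to $1\otimes(\zeta_n-1)$. It is $\mathcal E_{L,N}$-linear, again by the uniqueness in Hensel's lemma.

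**1.3.2. Lemma.** *Each $\mathcal L_\tau$ has rank one. For large $n$, $\mathrm{ev}_n$ induces an isomorphism $\mathcal L_\tau\otimes L(\zeta_n)\simeq H^1(G_L,C\otimes_LL(\zeta_n)(\chi_n^\tau))$.*

*Proof.* The sum of these maps is the natural map
$$H^1(G_K,L(\zeta_n)(\chi_n))\to H^1(G_K,C\otimes_{\mathbb Q_p}L(\zeta_n)(\chi_n)),$$
that is, the dual exponential. It is bijective when $\chi_n$ is ramified ([3, §3]). By Tate's theorem, each summand of the target is a line. $\square$

We fix a generator of each $\mathcal L_\tau$.

## 2. Iwasawa cohomology of a ramified $\mathbb Z_p$-extension

**2.1. The comparison isomorphism.** Let $V$ be a representation of $G_K$ which over $L$ is the rational Tate module of a connected $p$-divisible group, with $L$ enlarged as in 1.3. Choose a stable lattice $T$ and put $H(V)=H^1(G_K,T\otimes\Lambda(\kappa))$.

For large $n$ we have $H(V)\otimes\mathbb Q_p(\zeta_n)=H^1(G_K,V(\chi_n))$. Let $W_n$ be the image of the Bloch–Kato exponential in this space. For large $n$ it is also the kernel of $\exp^*$, because $D_{\rm cris}$ vanishes on $V(\chi_n)$ and on its dual ([3, §3]).

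Put $\mathbf V=\mathrm{Ind}_K^{\mathbb Q_p}V$. Let $\mathbf W\subset\mathbf V\otimes C$ be the Hodge–Tate component that is a sum of copies of $C(1)$. Let $L_0$ be the maximal unramified subfield of $L$, and put
$$D=D_{\rm cris}(\mathbf V|_{G_L})\subset\mathbf V\otimes t^{-1}\mathbf B^+.$$
Write $D=\bigoplus D_s$, where $\varphi$ has slope $s\in[0,1)$ on $tD_s$. Let $D_L^\dagger(\mathbf V)$ be the overconvergent $(\varphi,\Gamma)$-module of $\mathbf V$ over $\mathcal E_L^\dagger$ ([4]). By [1] and [2],
$$D_L^\dagger(\mathbf V)\otimes\mathcal R_L=\{x\in D\otimes_{L_0}\mathcal R_L:\ \theta_n(x)\in\mathrm{Fil}^0(D\otimes_{L_0}C)\text{ for large }n\},\tag{2.1}$$
where $\theta_n$ acts on $D$ by $\varphi^{-n}$. The natural map $\mathbf V\otimes C\to D\otimes_{L_0}C$ has kernel $\mathbf W$.

**2.1.1. Theorem.** *There is an isomorphism $\alpha:H(V)\otimes_\Lambda\mathcal E_L^\dagger\to D_L^\dagger(\mathbf V)$ with the following properties.*

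1) *For large $n$, $\theta_n(\alpha)$ maps $W_n\otimes C$ onto $\mathbf W$.*

2) *Under $\alpha$, the projectors of $D\otimes\mathcal R_L[1/t]$ onto the slope components come from endomorphisms $e_s$ of $H(V)\otimes\mathcal R^+[1/t]$.*

*Proof.* Put $D'=D_{\rm cris}(V|_{G_L})$ and $\widetilde V=(D'\otimes_{L_0}\mathbf B^+)^{\varphi=1}$. The fundamental exact sequence ([3], [6]) gives an exact sequence of Banach representations of $G_K$,
$$0\to V\to\widetilde V\to(D_{\rm dR}(V)/\mathrm{Fil}^0)\otimes_KC\to0.$$

*The projectors.* Let $S$ be the ring of a closed disc of radius $<1$, or of a closed annulus of $\mathcal R_L$. By Tate's normalised traces, the cohomology of $C\widehat\otimes S(\kappa)$ is that of $(1+X)^{\kappa(\gamma)}\gamma-1$ on $K_m\otimes S$, for large $m$. So its $H^0$ vanishes, and its $H^1$ is finitely generated and killed by $t$. Hence $H^+(S)=H^1(G_K,\widetilde V\widehat\otimes S(\kappa))$ is finitely generated, and
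$$tH^+(S)\subset H(V)\otimes S\subset H^+(S).$$
The slope projectors act on $\widetilde V$ and commute with $G_K$. Letting the discs grow, we obtain the $e_s$.

*The map.* Let $S$ be an annulus of $\mathcal R_L$ near the boundary. The map $\mathbf A\to\mathcal O$ extends to $\mathbf B^+\to\mathcal O\widehat\otimes S$, since $[\varpi]/X$ lies in the unit ball of $\mathcal O$. For the circle $|X|=\rho_n$, this extension has norm at most $\rho_n^{-1}$ with respect to $|\cdot|_n$. As $D=\bigoplus_\tau\tau D'$, the generators of the $\mathcal L_\tau$ give a map
$$\alpha:H^+(S)\to H^1\big(G_K,D'\otimes_{L_0}(\mathcal O'\widehat\otimes_{\mathcal E_N}S)(\kappa)\big)=D\otimes_{L_0}S.$$
It commutes with the slope projectors and with restriction to smaller annuli. It therefore induces $H(V)\to D\otimes\mathcal R_L$, compatibly with the $e_s$.

*The fibres.* By Lemma 1.3.2, $\theta_n\circ\alpha$ is specialisation at $\chi_n$ followed by
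$$H^1(G_K,\widetilde V\otimes L(\zeta_n)(\chi_n))\xrightarrow{\ \theta\ }H^1(G_K,D_{\rm dR}(V)\otimes_KC\otimes L(\zeta_n)(\chi_n))\simeq D\otimes_{L_0}L(\zeta_n).\tag{2.2}$$
The last isomorphism respects the filtrations. On classes coming from $V$, the first arrow is $\exp^*$, which takes values in $\mathrm{Fil}^0$. By (2.1), $\alpha$ maps $H(V)$ into $D_L^\dagger(\mathbf V)\otimes\mathcal R_L$.

The map (2.2) is injective for large $n$. Indeed, a class in its kernel comes from a class for $V$ that is killed by $\exp^*$. Such a class is in the image of the exponential, so it vanishes in the cohomology of $\widetilde V$.

*Boundedness.* Take a basis $(d_i)$ of $D$ adapted to the $\tau D'$ and to the slopes $s_i$. By Dieudonné–Manin, $|d_i|_n=O(p^{(s_i-1)n})$. The coordinates $q_i\in\mathbf B^+$ of a vector of $\mathbf V$ satisfy $|q_i|_n=O(p^{(1-s_i)n})$.

The projection of cochains onto $\mathcal L_\tau$ is a continuous linear form defined over $\mathcal E_{L,N}$, up to a fixed power of $p$. Its norm on the circles $|X|=\rho_n$ is therefore bounded. So for $z\in H(V)$, the coefficient of $d_i$ in $\alpha(z)$ has norm $O(p^{(1-s_i)n})$. Thus $|\alpha(z)|_n$ is bounded in a basis of $\mathbf V$, and $\alpha(z)\in D_L^\dagger(\mathbf V)$.

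*Bijectivity.* Take an annulus $S$ containing $\chi_n$, with $n$ large, and let $\mathcal K$ be the kernel of $\alpha$ on $H^+(S)$. The module $H^+(S)/\xi_n$ embeds in the source of (2.2), so $\mathcal K\subset\xi_nH^+(S)$. The target of $\alpha$ is torsion-free, so $\mathcal K=\xi_n\mathcal K$. By Nakayama's lemma, $\mathcal K$ is torsion. Hence $\alpha$ is injective on $H(V)\otimes\mathcal E_L^\dagger$. Both sides have dimension $\dim\mathbf V$, so $\alpha$ is bijective.

It follows that $\theta_n(\alpha)$ is invertible for large $n$. Its composite with $\mathbf V\otimes C\to D\otimes C$ has the same kernel as $\exp^*$, which gives 1). $\square$

**2.2. A logarithm matrix.** Let $A$ be an abelian variety over $K$, and put $H=H^1(G_K,T_pA\otimes\Lambda(\kappa))$. Choose a free submodule $H'=\Lambda^r\subset H$ such that $H/(H'+H_{\rm tors})$ is killed by a power of $p$. The $H^0$ and $H^2$ of $V_pA(\chi_n)$ vanish, so $H'\otimes\mathbb Q_p(\zeta_n)=H^1(G_K,V_pA(\chi_n))$ for all $n\ge0$. Let $W_n$ again be the image of the exponential, and put
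$$H^f_n=\{z\in H:z(\chi_j)\in W_j\text{ for }0\le j\le n\},\qquad \mathcal M=\{z\in H'\otimes\mathcal R^+:z(\chi_j)\in W_j\text{ for all }j\}.$$

Let $V\subset V_pA$ be the rational Tate module of the formal group of a semistable model of $A$. Then $H(V)\otimes\mathcal E^\dagger\subset H\otimes\mathcal E^\dagger$. The two meanings of $W_n$ agree for large $n$, because $V$ and $V_pA$ have the same tangent space. The next statement replaces the logarithm matrices of [21] and [24].

**2.2.1. Proposition.** *The module $\mathcal M$ has a basis whose matrix is $B=GPU$, with $G,U\in\mathrm{GL}_r(\widetilde{\mathbf B}^\dagger)$ and $P\in\mathrm M_r(\mathbf B^+)$. Moreover, there are $d\ge1$ and $0\le s_1\le\dots\le s_r\le1$ in $\frac1d\mathbb Z$ such that*
$$\varphi^d(P)=P\,\mathrm{diag}(p^{ds_i}),\qquad U_{ij}=0\ \text{ if }s_i>s_j.$$

*Proof.* Let $\mathcal M'\subset(H(V)/\text{tors})\otimes\mathcal R^+$ be defined by the conditions $z(\chi_n)\in W_n$ for all $n$ beyond a large bound. Let $\mathcal M_s\subset\mathcal M'$ be the kernel of $1-e_s$. These submodules are closed, hence free. By Theorem 2.1.1, $\alpha$ identifies $\mathcal M'\otimes\mathcal R_L$ with $tD\otimes\mathcal R_L$, and $\mathcal M_s\otimes\mathcal R_L$ with $tD_s\otimes\mathcal R_L$.

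In the latter module, $tD_s\otimes\mathcal E_L^\dagger$ is the set of $z$ with $|z|_n=O(p^{sn})$. This condition can be read in a basis of $H(V)\otimes\mathcal E^\dagger$, so it is stable under $\mathrm{Gal}(\mathcal E_L^\dagger/\mathcal E^\dagger)$. We obtain an $\mathcal E^\dagger$-structure $\mathcal M_s^\dagger$ on $\mathcal M_s\otimes\mathcal R$.

The space $\mathcal M_s^\dagger$ has a basis lying in $\mathcal M_s$, by Birkhoff factorisation. Indeed, given $Q\in\mathrm{GL}(\mathcal R)$, choose a matrix $Q'$ of Laurent polynomials with $|QQ'-1|<1$ on one circle. Write $QQ'=Q_+Q_-$, with $Q_+$ invertible inside the circle and $Q_-$ invertible outside it. Then $Q'Q_-^{-1}\in\mathrm{GL}(\mathcal E^\dagger)$, and $Q\cdot Q'Q_-^{-1}=Q_+$ has entries in $\mathcal R^+$.

Order these bases by slope. Append vectors $th_j$, of slope $1$, where the $h_j\in H'$ form a basis of a complement of $H(V)\otimes\mathcal E^\dagger$. The resulting vectors $b_i$ form a basis of $\mathcal M\otimes\mathcal R$. Their matrix is $GPU$, where:

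- $G$ is given by $\alpha^{-1}$ and the $h_j$;
- $P$ is the direct sum of $t\cdot\mathrm{Id}$ and of the matrix of a Dieudonné–Manin basis of $tD$ in a basis of $\mathbf V$;
- $U$ is block diagonal.

The modules $\mathcal M$ and $\bigoplus\mathcal R^+b_i$ differ at only finitely many points of the disc. By Hermite reduction over $\mathbb Q_p[X]$, an upper triangular matrix over $\mathbb Q_p(X)$ takes $(b_i)$ to a basis of $\mathcal M$. We absorb this matrix into $U$. $\square$

**2.3. Values at roots of unity.** Take finitely many triples $(K,\kappa,V)$ as in 2.1, and let $W_n$, $\mathbf V$, $\mathbf W$, $\alpha$ denote the direct sums. Let $H''$ be a free submodule of maximal rank of $\bigoplus H(V)$. For large $n$, put $W_n^+=W_n\cap(H''\otimes\mathbb Z_p[\zeta_n])$. It has rank $h=\dim\mathbf W$. Let $w_n$ generate $\wedge^hW_n^+$.

**2.3.1. Proposition.** *Let $f$ be a homogeneous polynomial on $\wedge^hH''$ with coefficients in $\Lambda$. Those of the values $f(w_n)\in\mathbb Z_p[\zeta_n]$ that are nonzero have bounded $\mathrm{ord}_p$.*

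*Proof.* Let $j=\deg f$ and $\mathbf V'=(\wedge^h\mathbf V)^{\otimes j}$, and let $w$ generate $(\wedge^h\mathbf W)^{\otimes j}$. The matrices $\theta_n(\alpha)^{\pm1}$ are bounded. So Theorem 2.1.1 gives $f(w_n)=c_n\,\theta_n(\ell)(w)$, where $\ell\in\mathrm{Hom}(\mathbf V',\widetilde{\mathbf B}^\dagger)$ is fixed and $\mathrm{ord}_pc_n$ is bounded.

Let $\breve{\mathbb Q}_p$ be the completed maximal unramified extension, with Frobenius $\sigma$. Let $\mathbf V_0\subset\mathbf V'\otimes\breve{\mathbb Q}_p$ be the smallest subspace whose $C$-span contains $w$. It is stable under inertia.

The Hodge–Tate weight of $w$ has multiplicity one in $\mathbf V'$. It therefore occurs in a single composition factor of the inertia module $\mathbf V'\otimes\breve{\mathbb Q}_p$, and that factor has multiplicity one. Thus $\mathbf V_0$ is the smallest submodule having this factor. Since $1\otimes\sigma$ permutes the composition factors, a power of it fixes $\mathbf V_0$.

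So $\mathbf V_0$ has a basis $(u_i)$ defined over a finite unramified extension of $\mathbb Q_p$. Write $w=\sum x_iu_i$. By minimality, the $x_i\in C$ are linearly independent over $\breve{\mathbb Q}_p$. Their span has an orthogonal basis. The valuations of that basis are distinct modulo $\mathbb Z$, because $C$ and $\breve{\mathbb Q}_p$ have the same residue field. Approximating the change of basis over a finite unramified extension, we may assume that the $\mathrm{ord}_px_i$ are distinct modulo $\mathbb Z$.

Now $\theta_n(\ell)(w)=\sum x_i\,\theta_n(\ell(\sigma^nu_i))$, and $\ell_i=\ell(\sigma^nu_i)\in\widetilde{\mathbf B}^\dagger$ depends periodically on $n$. Fix a residue class. If all the $\ell_i$ vanish, then $f(w_n)=0$. Otherwise, for each nonzero $\ell_i$, the number $\mathrm{ord}_p\theta_n(\ell_i)$ tends to an integer. The nonzero terms then have distinct and bounded valuations for large $n$. $\square$

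## 3. $\lambda$-invariants and $\mu$-invariants of sequences of modules

**3.1.** All statements in this section concern large $n$. A numerical sequence is *of Iwasawa type* if it equals $\mu_np^n+\lambda_n$, with $\mu_n,\lambda_n$ rational and periodic.

Call a sequence in $C^\flat$ *elementary* if, on each residue class modulo some integer, it is a quotient of two sequences of the form $\sum_ia_ib_i^{p^n}$, with nonvanishing denominator. The sums are finite and $a_i,b_i\in C^\flat$. Elementary sequences form a perfect ring.

**3.1.1. Lemma.** *On each residue class modulo a suitable integer, an elementary sequence either vanishes or has valuation of Iwasawa type.*

*Proof.* The $\overline{\mathbb F}_p$-span of the $b_i$ has a basis with distinct valuations. The coefficients of the $b_i$ in this basis lie in a finite field. So on a residue class we may assume that the $v(b_i)$ are distinct. Unless all the $a_i$ vanish, one term then dominates. $\square$

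A sequence in $W(C^\flat)/p^k$ is elementary if its Witt coordinates are. These sequences form a ring, which contains the constant sequences and the sequences $\varphi^n(b)$.

**Definition.** A sequence of submodules $\omega_n\Lambda^r\subset M_n\subset\Lambda^r$ is *regular* if, for every $k$, the submodule of $(\mathbf A/p^k)^r$ generated by $M_n$ is generated by finitely many elementary sequences of vectors. In a finitely generated $\Lambda$-module $\mathcal Y$, a sequence is regular if its inverse image under a surjection $\Lambda^r\to\mathcal Y$ is.

Sums of regular sequences are regular. So is $M+\omega_n\mathcal Y$ for a fixed submodule $M$. So is $f(M_n)+\omega_n\mathcal Y'$, for $f:\mathcal Y\to\mathcal Y'$ linear and $M_n$ regular. In particular, the choice of surjection does not matter. Write $(M:p^k)=\{y:p^ky\in M\}$.

**3.1.2. Proposition.** *If $M_n\subset\mathcal Y$ is regular, so is $(M_n:p)$. For each $k\ge0$, the $p$-rank of $p^k(\mathcal Y/M_n)$ is of Iwasawa type.*

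*Proof.* We may take $\mathcal Y=\Lambda^r$. Since $\mathbf A/p^{k+1}$ is flat over $\Lambda/p^{k+1}$, we may compute after this base change. Take elementary generators modulo $p^{k+1}$ and apply Gaussian elimination to their reductions modulo $p$. At each step choose a pivot of least valuation, and lift the multipliers by Teichmüller representatives. By Lemma 3.1.1 the choices can be made periodically in $n$, so the generators stay elementary.

Because $\omega_n\Lambda^r\subset M_n$, we end with $r$ generators whose reductions form a triangular matrix with nonzero diagonal. The other generators are divisible by $p$. The dimension of $\Lambda^r/(M_n+p\Lambda^r)$ is the sum of the valuations on the diagonal, which is of Iwasawa type.

Modulo $p^k$, the module $(M_n:p)$ is generated by the first $r$ generators together with the others divided by $p$. So it is regular. Finally, $p^k(\mathcal Y/M_n)\simeq\mathcal Y/(M_n:p^k)$. $\square$

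**3.2. The local conditions.**

**3.2.1. Proposition.** *The sequence $H_n^f\subset H$ of 2.2 is regular.*

*Proof.* We have $[\varpi]^{2p^n}\in(p,\omega_n^2)$. If $|p^{-k}[x]|_{n+2}\le1$ with $k\geq0$, then $v(x)\ge2kp^n$. Hence reduction modulo $\omega_n^2$ extends by continuity to
$$\mathbf B^+\to(\mathbf A/\omega_n^2)[1/p],\qquad\text{taking }\{|x|_{n+2}\le1\}\text{ into }\mathbf A/\omega_n^2.\tag{3.1}$$
These maps are compatible with $\varphi$. Since $\Lambda/\omega_n^2\to\mathbf A/\omega_n^2$ is injective modulo $p$, an element of $\mathcal R^+$ with $|x|_{n+2}\le1$ is congruent modulo $\omega_n^2$ to an element of $\Lambda$.

Fix $n_1$, and let $n=n_1+m$ with $d\mid m$. Put $\delta_n=\mathrm{diag}(p^{ms_i})$. Proposition 2.2.1 gives
$$B\delta_n=G\,\varphi^m(P)\,U_n,\qquad U_n=\delta_n^{-1}U\delta_n .$$
The off-diagonal blocks of $U_n$ are those of $U$ multiplied by growing powers of $p$. So $|U_n-U_\infty|_{n+2}\to0$, where $U_\infty$ is the block diagonal part of $U$.

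Scale $G$, $P$ and $U$ by powers of $p$ so that $|P|_{n_1+2}\le1$ and $|G|_{n+2},|U_n|_{n+2}\le1$. Then $|B\delta_n|_{n+2}\le1$, and $|\det B\delta_n|_{n+2}$ is bounded below. Choose $B_n\in\mathrm M_r(\Lambda)$ congruent to $B\delta_n$ modulo $\omega_n^2$. Its columns lie in $H^f_n$.

*The columns of $B_n$ almost generate.* The function $t_n=p^nt/\omega_n=\varphi^n(t/X)$ is congruent to $1$ modulo $\omega_n$ and vanishes at $\chi_j$ for $j>n$. Its norm $|t_n|_{n+2}$ is constant. If $z\in H'\cap H_n^f$, then $t_nz\in\mathcal M$, so $t_nz=B\delta_nx$ with $x\in(\mathcal R^+)^r$. Cramer's rule gives $|x|_{n+2}\le p^c$, with $c$ independent of $z$ and $n$. By (3.1), $p^cz\in B_n\Lambda^r+\omega_n\Lambda^r$. As $H/H^f_n$ has no $p$-torsion, we get, after increasing $c$,
$$H_n^f=(B_n\Lambda^r+H_{\rm tors}+\omega_nH:p^c).$$
By Proposition 3.1.2, it remains to show that $B_n\Lambda^r+\omega_n\Lambda^r$ is regular.

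*The matrices $B_n$ are elementary modulo $\omega_n$.* Choose $P_0\in\mathrm M_r(\mathbf A)$ congruent to $P$ modulo $\omega_{n_1}^2$, and fix $k$. Truncate the Teichmüller expansions of $G$ and $U_\infty$ modulo $p^{k+1}$. This gives matrices $G',U'$ with entries in $[\varpi]^{-a}\mathbf A$ for some $a$. For large $n$, the matrix
$$[\varpi]^{2a}\big(B\delta_n-G'\varphi^m(P)U'\big)$$
has entries in $\mathbf B^+$, and its norm $|\cdot|_{n+2}$ is at most $p^{-k}$. By (3.1),
$$[\varpi]^{2a}B_n\equiv[\varpi]^{2a}G'\varphi^m(P_0)U'\pmod{(p^k,\omega_n^2)}.$$
In $\mathbf A/p^k$, the element $[\varpi]^{2a}$ is not a zero divisor, and it divides $\omega_n$ for large $n$. So modulo $p^k$, the elementary sequence $G'\varphi^m(P_0)U'$ is integral and is congruent to $B_n$ modulo $\omega_n$. $\square$

## 4. Selmer groups

**4.1.** We return to $A/F$. Let $\kappa:G_F\to\mathbb Z_p$ be a surjection defining $F_\infty$. Let $\mathrm{Sel}_n$ be the $p^\infty$-Selmer group of $A/F_n$, and let $S_n$ be its Pontryagin dual. The torsion subgroup of $S_n$ is dual to $Ш_n$.

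Let $\Sigma$ be a finite set of places containing the archimedean, $p$-adic and bad places, and let $G_\Sigma$ be the Galois group with ramification restricted to $\Sigma$. Put $\mathcal T=T_p(A^t)\otimes\Lambda(\kappa)$ and $\mathcal A=\mathrm{Hom}(\mathcal T,\mu_{p^\infty})$. By Shapiro's lemma, $\mathcal A[\omega_n]$ computes the cohomology of $A[p^\infty]$ over $F_n$. We say that a sequence of groups has *bounded exponent* if a single power of $p$ kills all of them.

Let $G$ be $G_\Sigma$ or a decomposition group $G_v$. The map
$$H^1(G,\mathcal A[\omega_n])\to H^1(G,\mathcal A)[\omega_n]\tag{4.1}$$
is surjective, and its kernel $H^0(G,\mathcal A)/\omega_n$ has bounded exponent. Indeed, the kernel vanishes if $\kappa(G)=0$. Otherwise $H^0(G,\mathcal A)$ is cofinitely generated over $\mathbb Z_p$ with finite $\omega_n$-torsion, so $\omega_n$ is surjective on its divisible part.

Put $H_v=H^1(G_v,\mathcal T)$, which is dual to $H^1(G_v,\mathcal A)$. Let $H^f_{v,n}\subset H_v$ be the annihilator of the Kummer image of $\bigoplus_{w\mid v}A(F_{n,w})\otimes\mathbb Q_p/\mathbb Z_p$. There are three cases.

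- If $v\nmid p$, then $H^f_{v,n}=H_v$.
- If $v\mid p$ ramifies in $F_\infty$, Tate duality identifies $H^f_{v,n}$ with the module of 2.2 for $A^t$.
- If $v\mid p$ is unramified, put $H^f_{v,\infty}=\bigcap_nH^f_{v,n}$. Norms in unramified extensions are surjective on the identity component of the Néron model. So $H^f_{v,n}/(H^f_{v,\infty}+\omega_nH_v)$ has bounded exponent.

In each case $H_v/H^f_{v,n}$ has no $p$-torsion. So $H^f_{v,n}$ is regular by §3.

**4.1.1. Proposition.** *For each $k\ge0$, the $p$-rank of $p^kS_n$ is of Iwasawa type.*

*Proof.* Let $\mathcal Y$ and $\mathcal Y_v\supset H_v$ be the duals of the groups of cocycles $Z^1(G_\Sigma,\mathcal A)$ and $Z^1(G_v,\mathcal A)$. They are finitely generated over $\Lambda$, because $Z^1(G,A[p])$ is finite. Their quotients by $\omega_n$ are exactly the duals of the groups $Z^1(G,\mathcal A[\omega_n])$.

Consider the cocycles in $Z^1(G_v,\mathcal A[\omega_n])$ whose class lies in the Kummer image, and let $M_{v,n}\subset\mathcal Y_v$ be their annihilator. These cocycles form a divisible group, so $\mathcal Y_v/M_{v,n}$ has no $p$-torsion. By (4.1),
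$$M_{v,n}=(H^f_{v,n}+\omega_n\mathcal Y_v:p^c)$$
for a fixed $c$. Thus $M_{v,n}$ is regular.

The sum $M_n$ of $\omega_n\mathcal Y$ and of the images of the $M_{v,n}$, for $v\in\Sigma$, is therefore regular. The quotient $\mathcal Y/M_n$ is dual to the group of cocycles with class in $\mathrm{Sel}_n$. The coboundaries form a divisible subgroup of corank $2p^n\dim A$. Hence
$$\mathcal Y/M_n\simeq S_n\oplus\mathbb Z_p^{2p^n\dim A}$$
as groups, and Proposition 3.1.2 applies. $\square$

**4.2. Exponents.**

**4.2.1. Proposition.** *The torsion subgroups of the $S_n/\xi_nS_n$ have bounded exponent. So do the kernels of the maps $(S_n)_{\rm tors}\to(S_{n-1})_{\rm tors}$ dual to restriction.*

*Proof.* We may take $n$ large. Let $\mathcal X$ be the quotient of the dual of $H^1(G_\Sigma,\mathcal A)$ by the images of the $H_v$ for $v\nmid p$, and of the $H^f_{v,\infty}$ for unramified $v\mid p$. By 4.1, the map
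$$\mathcal X\Big/\Big(\omega_n\mathcal X+\sum_{v\text{ ramified}}\mathrm{im}\,H^f_{v,n}\Big)\to S_n$$
has kernel and cokernel of bounded exponent. The same then holds modulo $\xi_n$.

Apply 2.3 to the formal groups of $A^t$ at the ramified places, with lattices chosen so that $H''$ maps to $\mathcal X$. If $z\in H''$ lifts an element of $W_n^+$, then $\omega_{n-1}z\in\bigoplus H^f_{v,n}$. Moreover $\omega_{n-1}$ divides $p$ modulo $\xi_n$. So the image of $\bigoplus H^f_{v,n}$ in $\mathcal X/\xi_n$ contains the image of $pW_n^+$, with finite index. It suffices to bound the exponent of the torsion of
$$Q_n=\mathrm{coker}(W_n^+\to\mathcal X/\xi_n).$$

Choose a presentation $\Lambda^b\xrightarrow{R}\Lambda^a\to\mathcal X\to0$ and a lift $\iota:H''\to\Lambda^a$. Over $\mathbb Z_p[\zeta_n]$, consider the map
$$\Psi_n:(\Lambda^b\oplus H'')/\xi_n\to(\Lambda^a\oplus\wedge^{h+1}H'')/\xi_n,\qquad(x,z)\mapsto(Rx+\iota z,\ z\wedge w_n).$$
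Since $z\wedge w_n=0$ exactly when $z\in W_n^+$, the module $Q_n$ embeds in $\mathrm{coker}\,\Psi_n$. The torsion of this cokernel is killed by any nonzero minor of size $\mathrm{rank}\,\Psi_n$. The minors of $\Psi_n$ are the values at $w_n$ of finitely many homogeneous polynomials over $\Lambda$. Proposition 2.3.1 now gives the first assertion.

Since $p\in(\omega_{n-1},\xi_n)$, the kernel of $S_n\to S_n/\omega_{n-1}\oplus S_n/\xi_n$ is killed by $p$. So is the kernel of $S_n/\omega_{n-1}\to S_{n-1}$, because $\mathrm{res}\circ\mathrm{cor}=p$ on the invariants of $\mathrm{Gal}(F_n/F_{n-1})$. The second assertion follows from the first. $\square$

## 5. Growth and structure of the Shafarevich–Tate group

**5.1.** The results of §4 lead to the main theorem.

**5.1.1. Theorem.** *Let $A$ be an abelian variety over a number field $F$, let $p$ be a prime, and let $F_\infty/F$ be a $\mathbb Z_p$-extension. Let $m_k(n)$ be the number of cyclic factors of order $p^k$ of $Ш_n=Ш(A/F_n)(p)/\mathrm{div}$.*

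1) *For each $k\ge1$ there are rational numbers $\mu_{k,n}$ and $\lambda_{k,n}$, periodic in $n$, such that $m_k(n)=\mu_{k,n}p^n+\lambda_{k,n}$ for large $n$.*

2) *There is $c>0$ such that, for all $k$ and $n$, the group $Ш_n$ has at most $c\,p^{\,n-k/c}$ cyclic factors of order $>p^k$. The series $\mu_n=\sum_kk\,\mu_{k,n}$ converges uniformly in $n$, and*
$$\mathrm{ord}_p\,\sharp Ш_n=(\mu_n+o(1))\,p^n.$$

3) *Suppose that the corank of $\mathrm{Sel}_n$ is bounded. Then there are $k_0$ and $n_0$ such that, for $n\ge n_0$, restriction induces an isomorphism of Galois modules*
$$p^{k_0}Ш_n\xrightarrow{\ \sim\ }p^{k_0+1}Ш_{n+1},$$
*and $Ш_n$ has the decomposition $(*)$ of the introduction.*

4) *Under the same hypothesis, for large $n$,*
$$\mathrm{ord}_p\,\sharp Ш_n=\mu_np^n+\lambda n+\nu_n,$$
*where $\lambda$ is rational and $\mu_n,\nu_n$ are rational and periodic.*

*Proof.* 1) The number $m_k(n)$ is the difference of the $p$-ranks of $p^{k-1}S_n$ and $p^kS_n$. Apply Proposition 4.1.1.

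2) Let $p^a$, with $a\geq1$, kill the kernels in Proposition 4.2.1. For $j\le n$, the group $p^{aj}(S_n)_{\rm tors}$ is a subquotient of $(S_{n-j})_{\rm tors}$. Its $p$-rank is therefore $O(p^{n-j})$, by Proposition 4.1.1. Taking $j=n$ also shows that $p^{an+O(1)}$ kills $Ш_n$. This gives the bound. The remaining assertions follow from 1) by dominated convergence.

3) Let $\mathrm{Div}_n$ be the divisible part of $\mathrm{Sel}_n$. Restriction has finite kernel and the coranks are bounded, so $\mathrm{Div}_n\to\mathrm{Div}_{n+1}$ is surjective for large $n$. Let $I_n$ be the kernel of $\mathrm{Sel}_n\to H^1(F_\infty,A[p^\infty])$, and let $\bar I_n$ be its image in $Ш_n$. For large $n$, the kernel of $Ш_n\to Ш_{n+1}$ is then contained in $\bar I_n$.

The group $I_n$ lies in $H^1(F_\infty/F_n,A(F_\infty)[p^\infty])=A(F_\infty)[p^\infty]/\omega_n$. For large $n$ this is a fixed finite group, on which corestriction acts as the identity. Its decreasing subgroups $I_n$ and $I_n\cap\mathrm{Div}_n$ become stationary, say for $n\ge n_1$. So corestriction induces $\bar I_n\simeq\bar I_{n_1}$.

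If $p^{k_0}$ kills $Ш_{n_1}$, it follows that $\bar I_n\cap p^{k_0}Ш_n=0$. Thus *restriction is injective on $p^{k_0}Ш_n$* for large $n$. Choose $k_0$ so that this also holds for the isogenous variety $A^t$.

The Cassels–Tate pairing ([19, I.6]) puts $Ш_n$ in perfect duality with the corresponding group for $A^t$. It induces a perfect duality between their multiples by $p^{k_0}$, for which restriction and corestriction are adjoint. Hence *corestriction maps $p^{k_0}Ш_{n+1}$ onto $p^{k_0}Ш_n$.*

Since the coranks are stationary, $S_{n+1}/\xi_{n+1}$ is finite for large $n$. By Proposition 4.2.1, we may increase $k_0$ so that $p^{k_0}$ kills it. Then $p^{k_0}$ also kills its quotient $\omega_nS_{n+1}$. So $\mathrm{Gal}(F_{n+1}/F_n)$ acts trivially on $p^{k_0}Ш_{n+1}$, and $\mathrm{res}\circ\mathrm{cor}=p$ on this group. Therefore
$$\mathrm{res}(p^{k_0}Ш_n)=\mathrm{res}\circ\mathrm{cor}(p^{k_0}Ш_{n+1})=p^{k_0+1}Ш_{n+1}.$$
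This is the required isomorphism.

It gives $m_{k+1}(n+1)=m_k(n)$ for $k>k_0$ and $n\ge n_0$. Iterating yields $(*)$, where the $\mathbb Z/p^{n_0+c_i}$ are the cyclic factors of $Ш_{n_0}$ of order $>p^{k_0}$.

4) Let $r_k(n)$ be the $p$-rank of $p^kШ_n$. It is of Iwasawa type, by Proposition 4.1.1 and because the rank of $S_n$ is stationary. By 3),
$$\mathrm{ord}_p\,\sharp Ш_n=\sum_{k<k_0}r_k(n)+\sum_{j=n_0+1}^nr_{k_0}(j)+\mathrm{ord}_p\,\sharp\,p^{k_0}Ш_{n_0}.$$
This expression has the stated form, and its leading coefficient is $\mu_n$ by 2). $\square$

**Remark.** In 1), the period and the starting layer may depend on $k$. Under the hypothesis of 3), only the values $k\le k_0+1$ occur in $(*)$, so finitely many rational numbers determine all the groups $Ш_n$. The proof gives no effective bound for $k_0$ or $n_0$, and says nothing about the divisible part of $Ш(A/F_n)(p)$.

## 6. Examples

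**6.1. Elliptic curves over $\mathbb Q$.** Let $E/\mathbb Q$ be an elliptic curve, let $F/\mathbb Q$ be abelian, and let $F_\infty$ be the cyclotomic $\mathbb Z_p$-extension. By Rohrlich [23], $L(E,\chi,1)\ne0$ for all but finitely many characters $\chi$ of finite order of $\mathrm{Gal}(F_\infty/\mathbb Q)$. By Kato [12, §14], the $\chi$-part of the Selmer group is finite for these characters. So the coranks are bounded. All of Theorem 5.1.1 therefore holds unconditionally for $E$, including at $p=2$ and at primes of additive reduction.

**6.2. Supersingular reduction.** Take $F=\mathbb Q$, and let $p$ be an odd prime of good supersingular reduction. Let $\mu'_\pm,\lambda'_\pm$ be the invariants of [20, théorème 5.1.1], and let $s$ be the stationary corank.

Suppose that $\mu'_+=\mu'_-=0$. By Geng–Zhai [8] and Kato's divisibility, this holds for all but finitely many supersingular primes of $E$. Perrin-Riou's formula then says that, for large $n$,
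$$d_n:=\mathrm{ord}_p\frac{\sharp Ш_n}{\sharp Ш_{n-1}}=\frac{p^n}{p+1}+\lambda'_\pm-s,\qquad\pm=(-1)^n.$$

**6.2.1. Proposition.** *Under these hypotheses one can take $k_0=0$, and for $n\ge n_0$*
$$Ш_n\simeq\bigoplus_{j=n_0+1}^n(\mathbb Z/p^{\,n-j+1})^{m(j)}\oplus\bigoplus_i\mathbb Z/p^{\,n+c_i},\qquad m(j)=\frac{p-1}{p+1}\,p^{j-1}+(-1)^j(\lambda'_+-\lambda'_-).$$

*Proof.* We have $E(\mathbb Q_\infty)[p]=0$, so the groups $I_n$ of the previous proof vanish. For large $n$, restriction $Ш_{n-1}\to Ш_n$ is therefore injective and corestriction is surjective. The image of restriction is thus $\xi_nШ_n$.

The quotient $Ш_n/\xi_nШ_n$ is a $\mathbb Z_p[\zeta_n]$-module of length $d_n<p^{n-1}$, so it is killed by $\omega_{n-1}$. Hence $\omega_{n-1}^2$ kills $Ш_n$. As $p$ is odd, $\xi_n\equiv p+\binom p2\omega_{n-1}$ is $p$ times a unit modulo $\omega_{n-1}^2$. So restriction identifies $Ш_{n-1}$ with $pШ_n$. The $p$-rank of $Ш_n$ is then $d_n$, and $m_1(j)=d_j-d_{j-1}=m(j)$. $\square$

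In Kurihara's case, $\lambda'_+=-1/(p+1)$ and $\lambda'_-=-p/(p+1)$ ([20, §6.2]), so $m(j)=(p-1)(p^{j-1}+(-1)^j)/(p+1)$. In particular, the periodic coefficients in Theorem 5.1.1 cannot be replaced by constants.
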